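\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bA}{\mathbf A}
\newcommand{\bD}{\mathbf D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
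\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Integral points on norm form equations over $\F_q[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a separable extension of $k=\F_q(t)$ and let $P\in k[x]$ be a separable polynomial. The integral points of the variety $N_{K/k}(y)=P(x)$ have so far been understood only in special cases of small degree. In this paper, we prove an asymptotic formula for their number when $K$ and $P$ have arbitrary degrees, provided that $q$ is odd and exceeds a constant depending only on these two degrees. The main term is given by the Tamagawa measure of the Brauer--Manin set. As a consequence, the Brauer--Manin obstruction governs the integral Hasse principle and strong approximation, under a necessary unboundedness condition at infinity.

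\medskip
\noindent {\bf Key words:} norm form, integral point, Brauer--Manin obstruction, symmetric power, nearby cycles.

\medskip
\noindent {\bf Mathematics Subject Classification:} 11D57, 11T55, 14G12, 14F20.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F_q$ be a finite field of odd characteristic, let $k=\F_q(t)$, and let $\bA$ be the ad\`ele ring of $k$. Fix a separable field extension $K/k$ of degree $m$ and a separable polynomial $P\in k[x]$ of degree $d\ge1$. The norm form equation
$$X:\quad N_{K/k}(y)=P(x)$$
defines a smooth affine variety of dimension $m$. Fix a place $w$ of $k$, for instance $w=\infty$, and let $\bA^w$ be the ring of ad\`eles away from $w$. Conditions of integrality and congruence on $(x,y)$ amount to the choice of a compact open subset of $X(\bA^w)$. By the reciprocity law, $X(k)$ lies in the set $X(\bA)^{\Br}$ of adelic points orthogonal to the algebraic Brauer group $\Br_1X$. The following question makes sense over every global field.

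\begin{problem}\label{prob}
Is the Brauer--Manin obstruction the only obstruction to the existence and approximation of integral points on $X$, when $x$ is allowed to be large at $w$? What is the asymptotic number of these points?
\end{problem}

When $m=d=2$, the variety $X$ is a homogeneous space. Over number fields, strong approximation for such spaces was studied by Colliot-Th\'el\`ene and Xu \cite{CX}, and their integral points were counted by Borovoi and Rudnick \cite{BR} and by Wei and Xu \cite{WX}. Demarche and Harari \cite{DH} proved the approximation theorems over function fields. Colliot-Th\'el\`ene and Harari \cite{CH} treated families of homogeneous spaces, but the surfaces $y_1^2-by_2^2=P(x)$ with $d\ge3$ lie outside their method. For some of these surfaces, Gundlach \cite{Gu} and Mitankin \cite{Mi} obtained the integral Hasse principle with Brauer--Manin obstruction from Schinzel's hypothesis. Derenthal and Wei \cite{DW} proved an unconditional result for certain equations with $d=2$ and $m=4$, and showed that an unboundedness condition cannot be omitted. More is known about rational points \cite{BM,HW} and zero-cycles \cite{HW,TX}, but these results do not control denominators.

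A second line of work concerns the values of polynomials over $\F_q[t]$. For fixed large $q$, Sawin and Shusterman proved the twin prime conjecture \cite{SS1} and the quadratic Bateman--Horn conjecture \cite{SS2}. Bary-Soroker and Fehm \cite{BF} studied shifted sums of two squares when the degree is fixed and $q\to\infty$. Problem \ref{prob} requires a fixed $q$, a polynomial of any degree, and an extension which need not be abelian.

Our formula involves the following quantities. Write $E=k[x]/(P)=\prod_iE_i$, where $E_i$ is a field of degree $d_i$, and let $a\in E$ be the class of $x$. Put $L=K\otimes_kE$. Let $\rho_i+1$ be the number of factors of $K\otimes_kE_i$, and let $\rho=\sum\rho_i$. Let $\Xi$ be the finite group of characters in $H^1(k,\Q/\Z)$ which become trivial over $K$ and over every $E_i$. Set
$$\alpha=\frac1{|\Xi|}\prod_i\frac{d_i^{\rho_i}}{\rho_i!},\qquad \beta=|\Br_1X/\Br k|,\qquad \mathsf L(s)=\frac{\zeta_L(s)\zeta_k(s)}{\zeta_K(s)\zeta_E(s)}.$$
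For a place $v$, give mass $1$ to the maximal orders $\cO_v\subset k_v$ and $\cO_{K,v}\subset K_v=K\otimes k_v$. Let $\omega_v$ be the resulting measure $dx\,dy/d(N_{K/k}(y)-P(x))$ on $X(k_v)$. If $K$ has genus $g_K$ and $q_K$ constants, the Tamagawa measure on $X(\bA)$ is
$$\tau=q_K^{1-g_K}\cdot\lim_{s\to1}(s-1)^\rho\mathsf L(s)\cdot\prod_v\mathsf L_v(1)^{-1}\omega_v .$$
Finally, fix $\varpi\in k_w$ with $|\varpi|_w>1$, and a compact open set $\cU\subset\bA\times\bA_K$ whose $w$-components lie in $k_w^\times\times K_w^\times$. Let $\cU_j$ be the set of points of $X(\bA)$ which fall in $\cU$ when $(x_w,y_w)$ is replaced by $(\varpi^{-mj}x_w,\varpi^{-dj}y_w)$. Write $\cU_j^{\Br}=\cU_j\cap X(\bA)^{\Br}$ and $B=|\varpi|_w^{mj}$.

\begin{theorem}\label{main}
There is a constant $q_0(m,d)$ with the following property. If $q\ge q_0(m,d)$ is odd, then for all $K,P,w,\varpi,\cU$ as above, we have as $j\to\infty$
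$$\#\big(X(k)\cap\cU_j\big)=\alpha\beta\,\tau(\cU_j^{\Br})(\log B)^\rho+O\big(B(\log B)^{\rho-1}\big).$$
If $\rho=0$, the error term is $O(B^{1-\delta})$ for some $\delta>0$. Moreover, $\tau(\cU_j^{\Br})\asymp B$ for all large $j$ such that $\cU_j^{\Br}$ is nonempty.
\end{theorem}

\begin{theorem}\label{sa}
Suppose that $q\ge q_0(m,d)$ is odd.
\begin{enumerate}
\item Let $\mathcal V\subset X(\bA^w)$ be compact and open. Then $x$ takes infinitely many values on $X(k)\cap\mathcal V$ if and only if $|x_w|_w$ is unbounded on $(\mathcal V\times X(k_w))\cap X(\bA)^{\Br}$.
\item If $K$ has a place of local degree one above $w$, then $X(k)$ is dense in the projection of $X(\bA)^{\Br}$ to $X(\bA^w)$.
\end{enumerate}
\end{theorem}

These theorems solve Problem \ref{prob} over $\F_q(t)$ for all large odd $q$, prime fields included. Small and even $q$ remain open. The bound $q_0$ does not depend on the coefficients of $P$, the ramification of $K$ or the congruence conditions. The main term has the shape of Peyre's constant \cite{Pe}, and $\rho$ is the rank of $\Pic X$.

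As in the work of Hast and Matei \cite{HM} and Sawin \cite{Sa}, we combine information on cohomology in high degrees with a bound for Betti numbers. The main point is Theorem \ref{van}, which says that in high degrees only representations with one very long row occur. We prove it by specializing at infinity in the sense of Verdier \cite{Ve}. It then suffices to understand what happens when two zeros collide. The comparison used for this is modelled on the transfer of vanishing lines in \cite{GKR}.

The remaining sections are arranged as follows. Section 2 studies symmetric power sheaves on arithmetic progressions. Section 3 proves Theorem \ref{van}. Section 4 evaluates the character sums attached to $X$, and Section 5 deduces Theorems \ref{main} and \ref{sa}.

\section{The symmetric power sheaves}

In this section and the next one, we work over $\bar\F_q$ with coefficients in $\Lambda=\bar\Q_\ell$, $\ell\nmid q$, and we omit Tate twists. Let $\pi:\Gamma\to\PP^1$ be a finite map of degree $d$ from a smooth projective curve, possibly disconnected. Let $S$ be a finite nonempty subset of $\PP^1$ such that $\pi$ is \'etale over $U=\PP^1\setminus S$. Let $V$ be a lisse sheaf with finite monodromy on $\pi^{-1}(U)$.

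\subsection{Depth}
The sheaf $V^{(N)}$ on $\Sym^N\pi^{-1}(U)$ is the $S_N$-invariant part of the direct image of $V^{\boxtimes N}$ (see \cite{La}). Its stalk at $\sum e_v[v]$ is $\bigotimes_v\Sym^{e_v}V_v$.

Write $V=\bigoplus_\psi M_\psi\otimes\psi$, where each $\psi$ is an irreducible lisse sheaf on one component of $\pi^{-1}(U)$. The group $G=\mathrm{Aut}(V)=\prod \mathrm{GL}(M_\psi)$ acts on $V^{(N)}$ by polynomial representations of degree $N$, and all our constructions respect this action. For an irreducible representation $\bigotimes_\psi\mathbb S_{\lambda(\psi)}(M_\psi)$ and a component $c$ of $\Gamma$, consider the number
$$\sum_{\psi\text{ on }c}|\lambda(\psi)|-\max\{\lambda(\psi)_1:\psi\text{ on }c,\ \mathrm{rank}\,\psi=1\},$$
where $\max\emptyset=0$. The \emph{depth} of a polynomial representation is the largest of these numbers, over all $c$ and all irreducible constituents. It is at most the degree, and the Littlewood--Richardson rule gives
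\begin{equation}\label{lr}
\depth(R\otimes R')\le\depth R+\deg R'.
\end{equation}

We often use two consequences of excision and the Leray spectral sequence. If $Z$ is stratified, a constituent of $H^i_c(Z,\mathcal F)$ occurs in $H^i_c$ of some stratum. If $Z$ maps to $T$, it occurs in $H_c^{i'}$ of some fibre, with $i'\ge i-2\dim T$.

A complex $\mathcal F$ on a variety of dimension $n$ is called \emph{moderate} if $\dim\mathrm{supp}\,\mathcal H^s(\mathcal F)\le n-s$ for all $s$. In this case, for $Z$ locally closed of codimension at least $\gamma$,
\begin{equation}\label{mod}
H^i_c(Z,\mathcal F)=0\quad\text{for } i>2n-\gamma.
\end{equation}
On a smooth variety we put $\bD=R\mathcal Hom(-,\Lambda)$. For a finite map $f$ of smooth varieties whose image has codimension $i$, we have $\bD f_*=f_*\bD[-2i]$.

\subsection{The Koszul complex}
Let $\cG_n(V)$ be the pullback of $V^{(dn)}$ to $\Sym^nU$ under $\fr\mapsto\pi^*\fr$. Define lisse sheaves $W$ and $Q$ on $U$ by
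$$W_u=\bigotimes_{\pi(v)=u}V_v,\qquad Q_u=\Sym^2W_u\Big/\bigotimes_{\pi(v)=u}\Sym^2V_v .$$
Let $I$ be a set of $i$ disjoint pairs in $\{1,\dots,n\}$. It defines a diagonal $U^{n-i}\subset U^n$. On this diagonal, take the external product of one $Q$ for each pair and one $W$ for each remaining index, tensor it with $\det(\Lambda^I)$, and place it in degree $i$. The sum over all $I$ is an $S_n$-equivariant complex on $U^n$. Its differential adds one pair, by restricting to the diagonal and applying $W\otimes W\to Q$. Let $\cC_n(V)$ be the invariant part of its direct image on $\Sym^nU$. The inclusions $\bigotimes_v\Sym^eV_v\subset\Sym^eW_u$ define a map $\cG_n(V)\to\cC_n(V)$. We write
$$\cC_n^!=\bD\cC_n(V^\vee),\qquad \cG_n^!=\bD\cG_n(V^\vee).$$
A divisor is \emph{cubefree} if its multiplicities are at most $2$.

\begin{lemma}\label{loc}
On pairs of disjoint divisors, the pullback of $\cC^!_{e+n}$ under addition is $\cC^!_e\boxtimes\cC^!_n$. The complex $\cC^!_n$ is moderate, and equals $\cG^!_n$ on the cubefree locus. Its stalk at a cubefree divisor with $r$ double points lies in degrees $[0,r]$.
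\end{lemma}

\begin{proof}
Addition is \'etale on disjoint divisors, and no pair in $I$ can join the two divisors. This gives the first statement. The stalk of $\cC_n(V)$ at a cubefree divisor is a tensor product of factors $W_u$ and $[\Sym^2W_u\to Q_u]$, so it is a resolution of the stalk of $\cG_n(V)$. Finally, the $i$-th term of $\cC_n(V^\vee)$ is a summand of the direct image of a lisse sheaf under a finite map $U^{n-i}\to\Sym^nU$. It contributes to $\cC_n^!$ a sheaf in degree $i$, supported on the divisors which contain $2\fd$ for some effective $\fd$ of degree $i$. The other statements follow.
\end{proof}

\begin{lemma}\label{kos}
There is a constant $c_V\ge0$ such that, for every nonempty open $U'\subset U$, every lisse sheaf $\chi$ of rank one on $U'$, and all $n$ and $j$,
$$\depth H_c^{2n-j}\big(\Sym^nU',\cC_n^!\otimes\chi^{(n)}\big)\le 2dj+c_V.$$
\end{lemma}

\begin{proof}
After inverting $\chi$, we have to study the dual of $H^j(\Sym^nU',\cC_n(V^\vee)\otimes\chi^{(n)})$. Form $W$ and $Q$ from $V^\vee$, and put
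$$A_i=H^i(U',W\otimes\chi)^*,\qquad A_i'=H^i(U',Q\otimes\chi^2)^*.$$
These vanish for $i>1$. Consider the spectral sequence whose first page is the cohomology of the terms of the complex. By the K\"unneth formula, the dual of this page, summed over $n$, is the algebra
$$\big(\Sym A_0\otimes\textstyle\bigwedge A_0'\big)\otimes\big(\bigwedge A_1\otimes\Sym A_1'\big).$$
The four spaces of generators have $(n,j)=(1,0),(2,1),(1,1),(2,2)$ respectively. The first differential is a sum, over pairs of indices, of cup products followed by the projection to $Q$. So its dual is the derivation given by maps $A_0'\to\Sym^2A_0$ and $A_1'\to A_0\otimes A_1$. Filtering by the degree in $A_1'$, we see that our group is built from subquotients of the $(n,j)$-part of
$$\mathsf H\otimes\big(\textstyle\bigwedge A_1\otimes\Sym A_1'\big),$$
where $\mathsf H$ is the homology of the Koszul complex $\Sym A_0\otimes\bigwedge A_0'$. An element of bidegree $(n,j)$ has degree $dn$ for $G$. Hence the second factor contributes representations of degree at most $2dj$. If $A_0=0$, the same bound holds for the whole product.

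Suppose that $A_0\ne0$. Then $\chi^{-1}$ is one of the finitely many rank one constituents of $W$, and $\mathsf H$ does not depend on $U'$. Let $Z\subset H^0(U,W\otimes\chi)$ be the reduced cone of sections $s$ such that $s\otimes s$ maps to zero in $Q\otimes\chi^2$. The module $\mathsf H$ is finitely generated over $\Sym A_0$ and is killed by a power of the ideal of $Z$. Thus it has a finite filtration by quotients of $\cO(Z)\otimes R$, with $R$ a fixed finite-dimensional polynomial representation. By \eqref{lr}, it remains to show that $\cO(Z)$ has depth zero.

For $s\in Z$ and $u\in U$, the tensor $s_u\otimes s_u$ is invariant under exchanging the two copies of any one factor $V_v^\vee$. Therefore $s_u$ is a pure tensor. If $s\ne0$, its factors span a rank one subsheaf of $V^\vee$ on each component $c$. Such a subsheaf is given by a line in $M_{\psi_c}^*$ for some $\psi_c$ of rank one. So $Z$ is covered by $0$ and the images of finitely many equivariant maps from spaces $\prod_cM^*_{\psi_c}$. Hence $\cO(Z)$ embeds in a sum of representations $\Lambda$ and $\bigotimes_c\Sym M_{\psi_c}$, which have depth zero.
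\end{proof}

\subsection{Arithmetic progressions}
Let $J$ be a connected commutative affine algebraic group over $\bar\F_q$. A \emph{character sheaf} on $J$ is the rank one sheaf attached by the Lang isogeny to a character of $J(\F)$, for a finite field of definition $\F$. The next lemma is an elementary relative of the results of \cite{GL}.

\begin{lemma}\label{mel}
Let $\mathcal F$ be a bounded constructible complex on $J$, defined over a finite field. If $H^i_c(J,\mathcal F\otimes\chi)=0$ for all $i>i_0$ and all character sheaves $\chi$, then $\mathcal H^i(\mathcal F)=0$ for $i>i_0$.
\end{lemma}

\begin{proof}
First let $J=\mathbb G_a$ or $\mathbb G_m$. Let $\mathcal H^i$ be the top cohomology sheaf, and suppose that $i>i_0$. The hypercohomology spectral sequence shows that $H^1_c$ and $H^2_c$ of $\mathcal H^i\otimes\chi$ vanish, and that $H^0_c(\mathcal H^i\otimes\chi)$ injects into $H^2_c(\mathcal H^{i-1}\otimes\chi)$. The last group is zero for all but finitely many $\chi$. So $\mathcal H^i$ has no punctual sections, and $R\Gamma_c(\mathcal H^i\otimes\chi)=0$ for every $\chi$. By the trace formula and Fourier inversion, the trace function of $\mathcal H^i$ vanishes over every finite field of definition. Hence $\mathcal H^i=0$, a contradiction.

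If $\dim J>1$, choose a subgroup $J'\cong\mathbb G_a$ or $\mathbb G_m$, with quotient map $f$. By induction on the dimension, $Rf_!(\mathcal F\otimes\chi)$ lies in degrees $\le i_0$ for every $\chi$. Every character sheaf on $J'$ extends to $J$, so the first case applies to each coset of $J'$.
\end{proof}

Let $\cN$ be a line bundle of degree $n$ on $\PP^1$. Let $M$ be an effective divisor of degree $\mu\le n$ whose support contains $S$, and let $\gamma$ be a generator of $\cN|_M$. The sections $g$ of $\cN$ with $g|_M=\gamma$ form an affine space $\A(\cN,M,\gamma)$ of dimension $\nu=n+1-\mu$. Through $g\mapsto\dv g$, it is a fibre of the Abel--Jacobi map
$$\Sym^n(\PP^1\setminus M)\longrightarrow\Pic^n_M(\PP^1).$$
Let $\A_r(\cN,M,\gamma)$ be the open subset where $\dv g$ is cubefree with at most $r$ double points. We allow $r=\infty$.

\begin{lemma}\label{prog}
Suppose that $\mu\le n/8$. The group $H_c^{2\nu-j}(\A_r(\cN,M,\gamma),\cG^!_n)$ is zero for $j<0$. If $j\ge0$ and $r\ge2j+2$, its depth is at most $108dj+35d\mu+c_V$.
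\end{lemma}

\begin{proof}
We drop $(\cN,M,\gamma)$ from the notation. The part of $\A_\infty$ with exactly $i$ double points has dimension at most $\nu-i$ if $2i\le\nu$, and at most $i$ otherwise. By Lemma \ref{loc}, its cohomology lies in degrees $\le\max(2\nu-i,3i)$. This is at most $2\nu-i/2$, since $i\le n/2$ and $2\nu\ge7n/4$. This proves the first statement and reduces the second to the case $r=\infty$.

The generalized Jacobian $\Pic_M^0(\PP^1)$ is affine, and its character sheaves pull back to sheaves of the form $\chi^{(n)}$ (see \cite{Se}). Apply Lemma \ref{mel} to each isotypic part of the direct image of $\cC_n^!$ with compact supports. Together with Lemma \ref{kos}, it gives
\begin{equation}\label{whole}
\depth H_c^{2\nu-j}(\A,\cC_n^!)\le2d(j+2\mu)+c_V.
\end{equation}

We now use induction on $j$. Since depths are at most $dn$, we may assume that $108j+35\mu<n$. By \eqref{whole} and excision, it suffices to treat a constituent of $H_c^{2\nu-j-1}(\A\setminus\A_\infty,\cC_n^!)$. Let $\fb$ be the part of $\dv g$ formed by the points of multiplicity at least $3$. Its degree $e\ge3$ is upper semicontinuous, and $g\mapsto\fb$ is a morphism where $e$ is constant. Stratify by $e$ and by the top degree $s$ of the stalk $(\cC_e^!)_\fb$. On a stratum, $\fb$ moves in a subset of $\Sym^eU$ of codimension $h\ge\max(s,2e/3)$.

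Consider a stratum where our constituent occurs. Applying \eqref{mod} on $\Sym^nU$, we get $e\le3j/2+3\mu$, and therefore $\mu+e\le(n-e)/8$. Map the stratum to the variety of pairs $(\fb,g|_{2\fb})$, which has dimension $2e-h$. The fibres are spaces $\A_\infty(\cN(-\fb),M+\fb,\gamma')$ of dimension $\nu'=\nu-2e$, and on them $\cC^!_n=(\cC^!_e)_\fb\otimes\cG^!_{n-e}$. So the constituent occurs in the tensor product of a representation of degree $de$ with a group $H_c^{2\nu'-j'}(\A_\infty(\cN(-\fb),M+\fb,\gamma'),\cG^!_{n-e})$, where
$$0\le j'\le j+1-2h+s\le j+1-2e/3\le j-e/3.$$
By induction and \eqref{lr}, its depth is at most
$$de+108d(j-e/3)+35d(\mu+e)+c_V=108dj+35d\mu+c_V.\qedhere$$
\end{proof}

\section{Family of divisors}

In this section, we consider the divisors of the functions $g+\theta$, where $g$ comes from $\PP^1$. Let $\Delta$ be a divisor of degree $n\ge0$ supported on $S$. Let $\Theta$ be an effective divisor of degree $b$ on $\Gamma$ with support $\pi^{-1}(S)$. Let $\theta$ be a section of $\cO(\pi^*\Delta+\Theta)$ such that
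\begin{enumerate}
\item[(a)] $\theta$ does not vanish at any point of $\Theta$;
\item[(b)] the function $\theta$ takes $d$ distinct values on each fibre of $\pi$ over $U$.
\end{enumerate}
Put $\A=H^0(\PP^1,\cO(\Delta))$ and $\A^*=\A\setminus\{0\}$. For nonzero $(g,z)\in\A\times\A^1$, let $\fD(g,z)$ be the zero divisor of the section $g+z\theta$. It lies in $\pi^{-1}(U)$ when $z\ne0$, while
$$\fD(g,0)=\pi^*\dv g+\Theta.$$
Let $\cK$ be the pullback of $V^{(dn+b)}$ to $\A$ under $g\mapsto\fD(g,1)$.

\begin{theorem}\label{van}
There is a constant $C=C(d)\ge1$ such that, for all $j\ge0$,
$$\depth H_c^{2n+2-j}(\A,\cK)\le C(j+b)+c_V.$$
\end{theorem}

Extend $V$ by zero to $\Gamma$. For a family $\fE$ of divisors on $\Gamma$, parametrized by a variety over the $z$-line, let $V(\fE)$ be the pullback of $V^{(\deg\fE)}$. Let $\Psi(\fE)$ be its complex of nearby cycles at $z=0$. We write $\Psi=\Psi(\fD)$, a complex on $\A^*$. Nearby cycles commute with smooth pullback, proper direct image, duality and external products, and they preserve moderate complexes (see \cite[\S4]{Il}). In particular, $\Psi$ is moderate.

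\begin{lemma}\label{inf}
For $j\le n$, every constituent of $H_c^{2n+2-j}(\A,\cK)$ occurs in $H_c^{2n+2-j'}(\A^*,\Psi)$ for some $j'$ with $0\le j'\le j$.
\end{lemma}

\begin{proof}
We replace all sheaves by their isotypic parts for the given constituent, and put $i=2n+2-j$. Let $\iota:\A\to\PP^{n+1}$ be the usual compactification, and let $\mathcal F$ be the restriction of $R\iota_*\cK$ to the hyperplane $\PP^n$ at infinity. Since $i>n+1$, Artin vanishing gives $H^i(\A,\cK)=0$. Hence $H^{i-1}(\PP^n,\mathcal F)\ne0$. The Gysin sequence of $f:\A^*\to\PP^n$, applied to the top cohomology group of $\mathcal F$, shows that $H_c^{i'}(\A^*,f^*\mathcal F)\ne0$ for some $i'\ge i+1$.

The map $(g,z)\mapsto[g:z]$ is smooth, so $f^*\mathcal F=R\Gamma(I,\Psi)$, where $I$ is the inertia group at $z=0$. Up to a shift by $-1$, this is the cone of an endomorphism of the tame part of $\Psi$, which is a direct summand. Thus $\Psi$ has nonzero compactly supported cohomology in some degree $\ge i$. This degree is at most $2n+2$ by \eqref{mod}.
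\end{proof}

\subsection{Local models}\label{models}
Let $\mathcal B_e$ be the space of triples $(z,\fE,\gamma)$, where $\fE$ is an effective divisor of degree $e$ on $\Gamma$, and $\gamma$ is a section of $\cO(\Delta)$ over $\pi_*\fE$ such that $\gamma+z\theta$ vanishes on $\fE$. This makes sense because $\fE\le\pi^*\pi_*\fE$. Suppose that
$$\fD(g,0)=\fE_0+\dots+\fE_r+\fE',\qquad\sum_i\deg\fE_i\le n+1,$$
where the summands have disjoint images in $\PP^1$, and $\fE'$ is reduced and lies over $U$. The decomposition extends uniquely to an \'etale neighbourhood of $(g,0)$. This neighbourhood maps to the fibre product of the spaces $\mathcal B_{\deg\fE_i}$ over the $z$-line. The map is smooth, because the restriction of $g$ to a divisor of degree at most $n+1$ can be prescribed freely. The sheaf $V(\fE_i)$ comes from the $i$-th factor, and $V(\fE')$ is lisse. We draw two conclusions.
\begin{enumerate}
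\item[(M1)] The natural map $\Psi(\fE_0)\otimes\dots\otimes\Psi(\fE_r)\otimes V(\fE')\to\Psi$ is an isomorphism. The same holds for every partial sum of the divisors.
\item[(M2)] The complex $\Psi(\fE_i)$ is pulled back from $\mathcal B_{\deg\fE_i}$. So it is constant on any locus where $\fE_i$ and $g|_{\pi_*\fE_i}$ are fixed. It lies in degrees at most $\deg\fE_i$, the relative dimension of this model at the points considered.
\end{enumerate}

\begin{lemma}\label{dbl}
Suppose that $g$ has a zero of order two at $u\in U$, and let $\fE$ be the part of $\fD$ which specializes to $2\pi^*[u]$. Near $g$, the following statements hold.
\begin{enumerate}
\item For $z\ne0$, the natural map $V(\fE)\to\bD V^\vee(\fE)$ is an isomorphism.
\item $\mathcal H^0\Psi(\fE)=V(\fE)|_{z=0}$, and $\mathcal H^i\Psi(\fE)=0$ for $i\ge2$.
\item $\mathcal H^1\Psi(\fE)$ is a lisse sheaf on the smooth hypersurface $Y$ where the double zero persists, extended by zero.
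\end{enumerate}
\end{lemma}

\begin{proof}
We work \'etale locally. Since $q$ is odd, $g+z\theta$ has a unique nondegenerate critical point near each $v\in\pi^{-1}(u)$. Its critical value has the form $\xi_v=\xi+zh_v$, where $\xi=0$ is an equation of $Y$ and $h_v$ has the value $\theta(v)$ at our point. By (b), the differences $h_v-h_{v'}$ are units. The two zeros near $v$ are separated by a square root of $\xi_v$. Let $\mathcal L$ be the quadratic Kummer sheaf, extended by zero at the origin. Then
$$V(\fE)=\bigotimes_v\Big(\Sym^2V_v\oplus\big(\textstyle\bigwedge^2V_v\otimes\mathcal L(\xi_v)\big)\Big).$$
This is a sum of sheaves $\mathcal L_T=\bigotimes_{v\in T}\mathcal L(\xi_v)$, where $T\subset\pi^{-1}(u)$. For $z\ne0$ the hypersurfaces $\xi_v=0$ are smooth and disjoint, which gives (1).

Statements (2) and (3) are clear away from $Y$, and for the summands with $T=\emptyset$. Let $T\ne\emptyset$. The Milnor fibre of the smooth map $z$ at a point of $Y$ is connected. It meets the hypersurface $\xi_v=0$ for $v\in T$, along which $\mathcal L_T$ is extended by zero. Hence $\mathcal H^0$ vanishes on $Y$, as does $\mathcal L_T|_{z=0}$.

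Now blow up $\xi=z=0$. The special fibre and the strict transforms of the hypersurfaces $\xi_v=0$ form a normal crossings divisor. They cut out $d+1$ disjoint sections of the exceptional $\PP^1$-bundle over $Y$. As $\mathcal L_T$ is tame, its sheaves of nearby cycles are lisse on each section, and lisse and tamely ramified on the complement of the sections. Their direct images on $Y$ are therefore lisse. Thus all $\mathcal H^i\Psi(\fE)|_Y$ are lisse. Since $\Psi(\fE)$ is moderate, they vanish for $i\ge2$.
\end{proof}

\subsection{Duality}
Fix $e,r\ge0$ with $d(e+2r)+b\le n+1$. Let $Z$ be the variety of triples $(g,\fb,\fr)$ with $g\in\A^*$ and $\dv g=\fb+\fr$, where $\fb$ and $\fr$ are disjoint, $\deg\fb=e$, and $\fr\subset U$ is cubefree with at most $r$ double points. It is \'etale over $\A^*$. It is also open in the special fibre of the \'etale space of disjoint decompositions $\fD=\fD'+\fD''$, by setting
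$$\fD'=\pi^*\fb+\Theta,\qquad\fD''=\pi^*\fr.$$
By (M1), we have $\Psi=\Psi(\fD')\otimes\Psi(\fD'')$ on $Z$. Let $f_i:Z_i\to Z$ be the finite map which parametrizes the decompositions $\fr=2\fd+\fr'$ with $\deg\fd=i$. The variety $Z_i$ is smooth of dimension $n+1-i$, and $\fr'$ defines a smooth map $Z_i\to\Sym^{n-e-2i}U$.

\begin{lemma}\label{fil}
The complex $\Psi(\fD'')$ is a successive extension of complexes
$$f_{i*}\big(\Phi_i\otimes\cG^!(\fr')\big)[-i],\qquad0\le i\le r.$$
Here $\Phi_i$ is a lisse sheaf on which $G$ acts with degree $2di$. It is constant on every locus where $\fd$ and $g|_{2d\fd}$ are fixed.
\end{lemma}

\begin{proof}
Write $\Psi^\vee$ for nearby cycles formed with $V^\vee$. Along $Z_i$ we have $\fD''=\fE+\fE'$, where $\fE$ and $\fE'$ specialize to $2\pi^*\fd$ and $\pi^*\fr'$. Let $\Phi_i^\vee$ be the restriction of $\mathcal H^i\Psi^\vee(\fE)$ to $Z_i$. By (M1), (M2) and Lemma \ref{dbl}, it is lisse and has the stated constancy property, and $\mathcal H^0\Psi^\vee(\fE')$ is the pullback of $\cG(V^\vee)$ by $\fr'$. Projection to a K\"unneth component gives, by adjunction, a map
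$$\mathcal H^i\Psi^\vee(\fD'')\longrightarrow f_{i*}\big(\Phi_i^\vee\otimes\cG(V^\vee)(\fr')\big).$$
Both stalks are sums, over the choices of $i$ double points, of the product of $\mathcal H^1$ at these points and $\mathcal H^0$ at the others. So the map is an isomorphism. By Lemma \ref{dbl}(1), we have $\Psi(\fD'')=\bD\Psi^\vee(\fD'')$. The lemma follows on dualizing the canonical filtration, with $\Phi_i$ the dual of $\Phi_i^\vee$.
\end{proof}

\subsection{Estimation of the depth}
\begin{proof}[Proof of Theorem \ref{van}]
Depths are at most $dn+b$. So we may assume that $(j+b)/n$ is smaller than any given positive constant depending on $d$. All divisors that we fix below have degree $O_d(j+b)$, and hence the size conditions in Lemmas \ref{prog} and \ref{fil} hold. By Lemma \ref{inf}, it suffices to bound the depth of a constituent of $H_c^{2n+2-j}(\A^*,\Psi)$.

Let $\fb$ be the part of $\dv g$ formed by the points which lie in $S$ or have multiplicity at least $3$. The stratum $\deg\fb=e$ has codimension at least $2e/3$. By \eqref{mod}, our constituent occurs on a stratum with $e\le3j/2$. Put
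$$M=d\fb+\pi_*\Theta,\qquad\mu=\deg M=de+b,\qquad r=2(j+\mu)+2.$$
By \eqref{mod} again, we may remove the locus where $\dv g-\fb$ has more than $r$ double points. What remains is a subvariety of $Z$.

Map it to the variety of pairs $(\fb,g|_{\fb+M})$, which has dimension at most $e+\mu$. A fibre is a space $F=\A_r(\cO(\Delta-\fb),M,\gamma)$ of dimension $\nu=n+1-e-\mu$. By (M2), the complex $\Psi(\fD')$ is constant on $F$ and lies in degrees at most $\mu$. So our constituent occurs in the tensor product of a representation of degree $\mu$ with
$$H_c^{2\nu-j_1}(F,\Psi(\fD'')),\qquad j_1\le j+\mu.$$

Replace $\Psi(\fD'')$ by the $i$-th complex of Lemma \ref{fil}, for a suitable $i$. Map $f_i^{-1}(F)$ to the variety of pairs $(\fd,g|_{(2d+2)\fd})$, which has dimension $i+2di$. The fibres are spaces
$$F'=\A_{r-i}\big(\cO(\Delta-\fb-2\fd),M+2d\fd,\gamma'\big)$$
of dimension $\nu'=\nu-2i-2di$, and $\Phi_i$ is constant on them. Hence our constituent occurs in the tensor product of a representation of degree $\mu+2di$ with $H_c^{2\nu'-j'}(F',\cG^!)$, where $j'\le j_1-i$. Since $r-i\ge2j'+2$, Lemma \ref{prog} and \eqref{lr} bound its depth by
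$$\mu+2di+108dj'+35d(\mu+2di)+c_V.$$
The numbers $\mu$, $i$ and $j'$ are $O_d(j+b)$, and the theorem follows.
\end{proof}

\section{The character sums}

In this section, we return to $\F_q$ and fix an isomorphism $\Lambda\cong\mathbb C$. Let $\pi:\Gamma=\bigsqcup\Gamma_i\to\PP^1$ and $\varphi:\Gamma_K\to\PP^1$ be the curves of $E$ and $K$. Let $q_i$ be the number of constants of $E_i$. Degrees on $\Gamma_i$ are taken over $\F_{q_i}$.

Fix a finite nonempty set $S$ of places outside which $K$ is unramified and $P$ is integral, with unit leading coefficient and unit discriminant. Write $U=\mathrm{Spec}\,\cO_S$, and let $\dv_U$ denote the part of a divisor lying over $U$. A subscript $S$ on a field denotes the product of its completions above $S$. Fix a modulus $\ff$ on $\Gamma_K$ with support $\varphi^{-1}(S)$ and a character $\chi$ of finite order of the ray class group $\Pic_\ff(\Gamma_K)$. Put $V=\pi^*\varphi_*\chi$ and
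$$r_\chi(x)=\sum_{\fA\ge0,\ \varphi_*\fA=\dv_UP(x)}\chi(\fA).$$

Fix an open group $H_E$ of principal units of $E_S$ on which every character contained in some $V|_{\Gamma_i}$ is trivial. A \emph{box} is a product $\Omega\subset k_S$ of discs such that $\Omega-a$ lies in one coset of $H_E$ in $E_S^\times$. Define $n$ by $\vol\Omega=q^n$, and assume that $n\ge0$. Then
$$\cO_S\cap\Omega=x_0+H^0(\PP^1,\cO(\Delta))$$
for a divisor $\Delta$ of degree $n$ supported on $S$. At each place above $S$, the function $\theta=x_0-a$ is strictly larger than the radius of the disc. So conditions (a) and (b) of Section 3 hold for a unique $\Theta$.

For $x=x_0+g$, the divisor $\fD(x)=\dv_U(x-a)$ is $\fD(g,1)$. Its degree $N_i$ on $\Gamma_i$ does not depend on $x$, and its total degree over $\F_q$ is $N=dn+b$. By (b), $\pi$ maps $\fD(x)$ isomorphically onto $\dv_UP(x)$. Therefore $\cK$ is also the pullback of $(\varphi_*\chi)^{(N)}$, and its trace function is $r_\chi$.

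Let $r(v^e)$ be the number of effective divisors of $K$ with norm $e[v]$, and let $\varrho(v)$ be the number of roots of $P$ modulo $v$. Put
$$\mathfrak S=\lim_{s\to1^+}(s-1)^\rho\prod_{v\notin S}\Big(1+\varrho(v)\sum_{e\ge1}\frac{r(v^e)-r(v^{e-1})}{|v|^{es}}\Big).$$
With $C$ as in Theorem \ref{van}, set
$$q_0(m,d)=(24m+24d+60)^{96d^2C}.$$
From now on $q\ge q_0(m,d)$. In this section, implied constants are independent of $\Omega$.

\begin{theorem}\label{sum}
There is $\delta>0$ such that, for every box with $b\le n/(12dC)$,
$$\sum_{x\in\cO_S\cap\Omega}r_\chi(x)=q^{n+1}\sum_\eta\eta(\fD(x_0))\,p_\eta\big((N_i)_i\big)+O(q^{(1-\delta)n}).$$
Here $\eta=(\eta_i)$ runs over the tuples of characters such that $\eta_i$ occurs in $V|_{\Gamma_i}$, say with multiplicity $m_i$. The polynomial $p_\eta$ is independent of $\Omega$ and has degree less than $m_i$ in $N_i$. If $V\otimes\eta^{-1}\cong\pi^*\varphi_*\Lambda$, its top term is
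$$\mathfrak S\prod_i\frac{(N_i\log q_i)^{\rho_i}}{\rho_i!}.$$
\end{theorem}

\subsection{Betti numbers}
Wan and Zhang \cite[\S1.1]{WZ} proved the following bound. If $Z\subset\A^h$ is defined by any number of equations of degree at most $D$, then
\begin{equation}\label{wz}
\sum_i\dim H^i_c(Z,\Lambda)<3(24D+12)^h.
\end{equation}

\begin{lemma}\label{betti}
We have $\sum_i\dim H^i_c(\A_{\bar\F_q},\cK)\ll(N+1)^m(24m+24d+60)^{3N}$.
\end{lemma}

\begin{proof}
We work over $\bar\F_q$. The sheaf $\cK$ is the direct image of $\chi^{(N)}$ from the variety of pairs $(g,\fA)$ with $\varphi_*\fA=\dv_UP(x_0+g)$. There are at most $(N+1)^m$ choices for the degrees of $\fA$ on the components of $\Gamma_K$. Fix one of them, call the resulting variety $Y$, and fix an effective divisor $\fA_0$ over $U$ with these degrees. On $Y$, the sheaf $\chi^{(N)}$ is the pullback under $\fA\mapsto[\fA-\fA_0]$ of a fixed rank one sheaf of finite order on $J=\Pic^0_\ff(\Gamma_K)$.

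Fix an effective divisor $\fE_0$ over $U$ of large degree on each component. Every point of $J$ has the form $[\fE_0-\fE]$ with $\fE$ effective and lying over $U$. Moreover, $\fE$ is the polar divisor of a rational function. Spreading out from generic points, we partition $J$ into finitely many pieces, each covered by an affine variety $T$ with the following properties.
\begin{itemize}
\item The covering is a composite of finite \'etale and finite radicial surjections, and the rank one sheaf is constant on $T$.
\item There is an algebraic family $(\fE_u)_{u\in T}$ of divisors as above.
\item $\fE_u$ is the polar divisor of $s_u/s_u'$, and $\varphi_*\fE_u$ is the zero divisor of $s''_u$. Here $s_u,s_u',s_u''$ are sections of fixed line bundles, depending algebraically on $u$.
\end{itemize}
These data do not depend on $\Omega$. After adding coordinates, we may assume that $T$ is defined by quadrics and that the three sections are linear in $u$.

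It suffices to bound the Betti numbers of each $Y\times_JT$. At a point of this variety there is a unique $y\in H^0(\cO(\fA_0+\fE_0))$ with $y\equiv1\bmod\ff$ and zero divisor $\fA+\fE_u$. So $Y\times_JT$ is the variety of tuples $(u,g,y,y',c)$, where $y,y'\in H^0(\cO(\fA_0+\fE_0))$ and $c$ is a scalar, such that
$$y\equiv1\bmod\ff,\qquad ys_u=y's_u',\qquad N_{K/k}(y)=c\,s_u''\,P(x_0+g).$$
In the last equation we identify two line bundles of the same degree on $\PP^1$. There are at most $3N+O(1)$ variables, and the equations have degree at most $m+d+2$. Now apply \eqref{wz}.
\end{proof}

\subsection{The main term}
We separate the main term according to the length of the first row, as Rodgers \cite{Ro} does for factorization functions.

\begin{proof}[Proof of Theorem \ref{sum}]
Put $R=\lfloor n/(3d)\rfloor$. Write $\cK=\cK^\sharp\oplus\cK^\flat$, where $\cK^\sharp$ is the sum of the isotypic parts of depth at most $R$. Frobenius normalizes $G$ and preserves depth, so this decomposition is defined over $\F_q$. By Theorem \ref{van}, $H_c^{2n+2-j}(\A_{\bar\F_q},\cK^\flat)$ vanishes unless $j\ge n/(4dC)-O(1)$. The sheaf $\cK^\flat$ has weight zero and $N\le2dn$. Hence Deligne's bound \cite{De} and Lemma \ref{betti} show that $\cK^\flat$ contributes
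$$\ll n^m(24m+24d+60)^{6dn}q^{n-n/(8dC)}\le n^mq^{n-n/(16dC)}.$$

We turn to $\cK^\sharp$, whose trace is a product over $i$. We first consider one curve $\Gamma_i$ and omit the index $i$ from $N_i$, $\fD$ and $V$. Since $N\ge n>2R$, each constituent has a unique $\psi$ of rank one with $\lambda(\psi)_1\ge N-R$. Only those $\psi$ which are fixed by Frobenius contribute to the trace. For such a $\psi$, the sheaf $M_\psi\otimes\psi$ is a sum of characters, which differ by characters of the constant field. Each of them is constant on the divisors $\fD(x)$, by the definition of a box. After twisting, we may therefore assume that $\psi$ is trivial. Write $V=M_\psi\oplus V'$, and let $\omega=(\omega_1,\dots,\omega_h)$ be the eigenvalues of Frobenius on $M_\psi$. They are roots of unity.

Let $s_\lambda$ be the Schur polynomials. Define $\phi_\lambda(\fD)$ by
\begin{equation}\label{schur}
\sum_{\fa_1+\dots+\fa_h=\fD}y_1^{\deg\fa_1}\cdots y_h^{\deg\fa_h}=\sum_\lambda\phi_\lambda(\fD)s_\lambda(y_1,\dots,y_h),
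\end{equation}
the sum being over effective divisors defined over $\F_{q_i}$. Thus $\phi_\lambda$ is the trace function of the multiplicity sheaf of $\mathbb S_\lambda(M_\psi)$ in $M_\psi^{(|\lambda|)}$. Let $t'$ be the trace function of the symmetric powers of $V'$. The contribution of $\psi$ to the trace of $\cK^\sharp$ at $\fD$ is
\begin{equation}\label{sharp}
\sum_{|\sigma|+e\le R}c_{\sigma,e}(\fD)\,s_{(N-e-|\sigma|,\sigma)}(\omega),
\end{equation}
where $\sigma$ runs over partitions with fewer than $h$ rows, and
$$c_{\sigma,e}(\fD)=\sum_{\fe\le\fD,\ \deg\fe=e}t'(\fe)\,\phi_{(N-e-|\sigma|,\sigma)}(\fD-\fe).$$

Expanding the bialternant formula along the first row gives
\begin{equation}\label{row}
s_{(l,\sigma)}(y_1,\dots,y_h)=\sum_{j=1}^h\frac{y_j^{l+h-1}s_\sigma(y_1,\dots,\widehat{y_j},\dots,y_h)}{\prod_{j'\ne j}(y_j-y_{j'})}.
\end{equation}
Set $y_1=1$ and $y=(y_2,\dots,y_h)$. Then $s_{(l,\sigma)}(1,y)\prod_{j\ge2}(1-y_j)$ agrees with $s_\sigma(y)$ in degrees at most $l$. Also, both vanish in degrees below $|\sigma|$. Since $N>2R$, it follows from \eqref{schur} that, in total degrees at most $R$,
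\begin{equation}\label{gen}
\sum_{\sigma,e}c_{\sigma,e}(\fD)s_\sigma(y)u^e\equiv\prod_{j\ge2}(1-y_j)\sum_{\fa_2+\dots+\fa_h+\fe\le\fD}t'(\fe)u^{\deg\fe}\prod_{j\ge2}y_j^{\deg\fa_j}.
\end{equation}

Now multiply \eqref{gen} over $i$, with separate variables, and average over $x$. Only subdivisors of $\fD(x)$ of total degree at most $dR\le n$ occur, and $x$ is equidistributed modulo their norms. Above a place $v\notin S$, at most one place $\fp$ divides $x-a$. It is one of the $\varrho(v)$ places of relative degree one, and $\fp^e$ divides $x-a$ with density $|v|^{-e}$. So, in the degrees considered, the average agrees with
$$F=\mathsf Z\cdot\prod_{i}\prod_{j\ge2}(1-y_{ij}),$$
where $\mathsf Z$ is an Euler product over $v\notin S$ which does not depend on $\Omega$.

Suppose that the variables with index $i$ have absolute value at most $q_i^{1/4}$. Then the quotient of $\mathsf Z$ by
$$\prod_i\Big(L(V_i',u_i/q_i)\prod_{j\ge2}Z(\Gamma_i,y_{ij}/q_i)\Big)$$
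has Euler factors $1+O(|v|^{-3/2})$. Each $L(V_i',\cdot)$ is a polynomial, because $V_i'$ has no geometrically trivial constituent. The factors $1-y_{ij}$ cancel the poles of the zeta functions. So $F$ is holomorphic and bounded on this polydisc. Its coefficients in the basis $\prod_is_{\sigma_i}(y_i)u_i^{e_i}$ are Taylor coefficients of the product of $F$ with Vandermonde determinants. Hence they are $O(q^{-\sum(|\sigma_i|+e_i)/4})$. When all $|\sigma_i|+e_i\le R$, they are the averages of $\prod_ic_{\sigma_i,e_i}$.

Next, \eqref{row} is the sum of the finite residues of
$$T^{l+h-1}\sum_{j\ge0}(-T)^js_{\sigma/1^j}(y_1,\dots,y_h)\Big/\prod_j(T-y_j).$$
In this form it remains valid for repeated arguments. Thus $s_{(l,\sigma)}(\omega)$ is a sum, over the distinct eigenvalues $\omega_0$, of $\omega_0^l$ times a polynomial in $l$. The coefficients grow polynomially with $|\sigma|$. If $\omega_0$ has multiplicity $m_0$, the top term is
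$$\frac{l^{m_0-1}}{(m_0-1)!}\cdot\frac{s_\sigma(\omega')}{\prod_{\omega_j\ne\omega_0}(1-\omega_j/\omega_0)},$$
where $\omega'$ is $\omega$ with one copy of $\omega_0$ removed. Insert this in \eqref{sharp}, multiply over $i$, average, and extend the sum to all $(\sigma_i,e_i)$. The last step changes the average by $O(n^{O(1)}q^{-R/4})$. The pairs $(\psi,\omega_0)$ on $\Gamma_i$ correspond to the characters $\eta_i$, so we obtain the stated formula.

The top coefficient of $p_\eta$ comes from the value of $F$ at $y=\omega'/\omega_0$ and $u=1/\omega_0$, for each $i$. Multiply these arguments by $q_i^{1-s}$ and let $s\to1^+$. We find that the coefficient is
$$\lim_{s\to1^+}\mathsf Z\cdot\prod_i\frac{(1-q_i^{1-s})^{m_i-1}}{(m_i-1)!}.$$
In this specialization of $\mathsf Z$, a divisor is weighted by its coefficient in $L(V\otimes\eta^{-1},s)/\zeta_E(s)$. If $V\otimes\eta^{-1}\cong\pi^*\varphi_*\Lambda$, then $m_i=\rho_i+1$, and this coefficient at $\fp^e$ is $r(v^e)-r(v^{e-1})$. This proves the last statement.
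\end{proof}

\section{The asymptotic formula}

In this section, we sum Theorem \ref{sum} over $\chi$ and identify the leading terms with the elements of the Brauer group. Class field theory allows us to view Galois characters as id\`ele class characters.

\subsection{The Brauer group}
Let $\cP$ be the group of pairs $(\chi,\eta)\in H^1(K,\Q/\Z)\times H^1(E,\Q/\Z)$ with $\chi_L=\eta_L$. The diagonal map $H^1(k,\Q/\Z)\to\cP$ has kernel $\Xi$. The following computation is of a standard kind; see \cite[\S5.4]{CS} for the general facts used.

\begin{lemma}\label{br}
The classes $\mathrm{Cor}_{K/k}(y,\chi)-\mathrm{Cor}_{E/k}(x-a,\eta)$ induce an isomorphism from the cokernel of $H^1(k,\Q/\Z)\to\cP$ onto $\Br_1X/\Br k$. This group is finite.
\end{lemma}

\begin{proof}
Let $X^s$ be the base change of $X$ to a separable closure $k^s$. Write $\Z[K]$, $\Z[E]$ and $\Z[L]$ for the permutation modules. The open subset $P(x)\ne0$ of $X^s$ has trivial Picard group. Its units modulo constants are generated by the conjugates of $y$ and $x-a$, with one relation. The components of its complement form a basis of $\Z[L]$. So $X^s$ has only constant units, and we have an exact sequence
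$$0\to(\Z[K]\oplus\Z[E])/\Z\to\Z[L]\to\Pic X^s\to0.$$
Thus $\Pic X^s=(\Z[K]/\Z)\otimes(\Z[E]/\Z)$ is torsion free, and $H^1(k,\Pic X^s)$ is finite. Since $H^3(k,\Z)=0$, the sequence identifies this group with the cokernel in the statement.

The group $\Br_1X$ is the kernel of $H^2(k,k^s(X)^\times)\to H^2(k,\mathrm{Div}\,X^s)$, and $\Br_1X/\Br k$ injects into $H^1(k,\Pic X^s)$. The given class maps to $\chi_L-\eta_L=0$ in $H^2(k,\Z[L])$, so it lies in $\Br_1X$. Its image in $H^1(k,\Pic X^s)$ is the class of $(\chi,\eta)$, up to sign. The lemma follows.
\end{proof}

At a point of $X(k_v)$ with $P(x)\ne0$, the local invariant of this class, written multiplicatively, is $\chi_v(y)\eta_v(x-a)^{-1}$.

\subsection{Cells}
Choose $S\ni w$ as in Section 4, so large that $\cU=\cU_S\times\prod_{v\notin S}(\cO_v\times\cO_{K,v})$ and that a fixed set of representatives in $\cP$ for $\Br_1X/\Br k$ is unramified outside $S$. Let $H\subset K_S^\times$ be the group of units congruent to $1$ modulo $\ff$. Take $\ff$ so large that $\cU_S$ is stable under multiplication of $y$ by $H$, and that the characters $\chi$ of the representatives are trivial on $H$.

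Extend each of the $h_\ff$ characters of the finite group $\Pic_\ff^0(\Gamma_K)$ to a character of finite order of $\Pic_\ff(\Gamma_K)$, and let $\mathcal X$ be the set of these extensions. Choose $H_E$ suitable for all $\chi\in\mathcal X$, and such that $N_{E/k}H_E\subset N_{K/k}H$. We write $NH$ for the last group.

For a box $\Omega$ and $\zeta\in K_S^\times$ with $P(\Omega)\subset N_{K/k}(\zeta H)$, the \emph{cell} $\mathcal W(\Omega,\zeta)$ is the set of points of $X(\bA)$ which are integral outside $S$ and satisfy $x_S\in\Omega$ and $y_S\in\zeta H$.

\begin{lemma}\label{cell}
A cell $\mathcal W$ is either contained in $X(\bA)^{\Br}$ or disjoint from it, and $\tau(\mathcal W)/\vol\Omega$ is a positive constant. If $b\le n/(12dC)$, then
$$\#(X(k)\cap\mathcal W)=\frac\beta{|\Xi|}\,\tau\big(\mathcal W\cap X(\bA)^{\Br}\big)\prod_i\frac{(N_i\log q_i)^{\rho_i}}{\rho_i!}+O(q^nn^{\rho-1}).$$
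If $\rho=0$, the error term is $O(q^{(1-\delta)n})$.
\end{lemma}

\begin{proof}
Let $\cP_H\subset\cP$ be the group of pairs with $\chi$ unramified outside $S$ and trivial on $H$. Then $\eta$ is also unramified outside $S$, and it is trivial on $H_E$. At an integral point over $v\notin S$, the local invariant of such a pair is trivial. This is clear if $P(x)$ is a unit. Otherwise $x-a$ is a nonunit at a single place $\fp$, with $E_\fp=k_v$, and there $\chi_v=\eta_\fp\circ N_{K/k}$. The case $P(x)=0$ follows by continuity. So the Brauer--Manin pairing is constant on $\mathcal W$, with value
$$\epsilon(\chi,\eta)=\chi_S(\zeta)\eta_S(x-a)^{-1},\qquad x\in\Omega.$$
This proves the first statement.

We next compute $\tau(\mathcal W)$. Put
$$I=\Big[\prod_{v\in S}\cO_v^\times:NH\Big],\qquad I_K=\Big[\prod_{v\in S}\cO_{K,v}^\times:H\Big],\qquad z_v=\frac{\vol\cO_{K,v}^\times}{\vol\cO_v^\times}=\frac{\zeta_{k,v}(1)}{\zeta_{K,v}(1)}.$$
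The norm sends Haar measure on a coset of a compact open group of units to a multiple of Haar measure on its image. So the places of $S$ contribute $q^n(I/I_K)\prod_{v\in S}z_v$. A place $v\notin S$ contributes
$$z_v\int_{\cO_v}r\big(v^{\mathrm{ord}_vP(x)}\big)\,dx.$$
The integral is the Euler factor of $\mathfrak S$ at $s=1$. It is positive because $q>d$, and the Euler factors of $\mathfrak S$ agree with those of $\zeta_L/\zeta_E$ up to $1+O(|v|^{-2})$. Hence $\mathfrak S>0$. Write $q_K=q^f$, and let $h_K$ be the class number of $K$. The class number formula reads
$$\frac{\zeta_k}{\zeta_K}(1)=\frac{qf(q_K-1)}{(q-1)h_Kq_K^{1-g_K}},$$
and $h_\ff=h_KI_K/(q_K-1)$. Therefore
\begin{equation}\label{tam}
\tau(\mathcal W)=\frac{fI}{(q-1)h_\ff}\,\mathfrak S\,q^{n+1}.
\end{equation}

Now we count. Choose $y_0\in K^\times\cap\zeta H$. A rational point of $\mathcal W$ gives a pair $(x,\fA)$, with $x\in\cO_S\cap\Omega$ and $\fA=\dv_Uy$. Here $\varphi_*\fA=\dv_UP(x)$, and $\fA$ is in the ray class of $\dv_Uy_0$. Conversely, such a pair determines a unique $y\in K^\times\cap\zeta H$ with $\dv_Uy=\fA$. The quotient $N_{K/k}(y)/P(x)$ is an $S$-unit and a principal unit at $S$, so it equals $1$. The norm condition already forces $\deg\fA=\deg\dv_Uy_0$. By orthogonality,
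$$\#(X(k)\cap\mathcal W)=\frac1{h_\ff}\sum_{\chi\in\mathcal X}\chi_S(\zeta)\sum_{x\in\cO_S\cap\Omega}r_\chi(x).$$

Apply Theorem \ref{sum}. The sheaf $V$ is induced from the character $\chi_L$ of $L$. By Frobenius reciprocity, $m_i\le\rho_i+1$, with equality for all $i$ exactly when $(\chi,\eta)\in\cP$. In that case $V\otimes\eta^{-1}\cong\pi^*\varphi_*\Lambda$. The other pairs contribute to the error term, and there are none if $\rho=0$. Since $\eta(\fD(x))=\eta_S(x-a)^{-1}$, the leading term is
\begin{equation}\label{lead}
\frac{\mathfrak S\,q^{n+1}}{h_\ff}\prod_i\frac{(N_i\log q_i)^{\rho_i}}{\rho_i!}\sum_{(\chi,\eta)\in\cP,\ \chi\in\mathcal X}\epsilon(\chi,\eta).
\end{equation}

It remains to count the pairs in each Brauer class. Let $\Xi_H$ be the group of characters of $k$ which are unramified outside $S$ and trivial on $NH$. By Lemma \ref{br} and our choices, the sequence
$$0\to\Xi\to\Xi_H\to\cP_H\to\Br_1X/\Br k\to0$$
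is exact. The group $\Xi_0$ of characters of the constant field has index $I/(q-1)$ in $\Xi_H$. Put $e=|\Xi\cap\Xi_0|$. Each Brauer class consists of $eI/((q-1)|\Xi|)$ orbits of $\Xi_0$. The group $\Xi_0$ maps onto the characters of the constant field of $K$, with kernel of order $f$. So each orbit has $f/e$ members with $\chi\in\mathcal X$. Thus the sum in \eqref{lead} equals $\beta fI/((q-1)|\Xi|)$ if the character $\epsilon$ of $\Br_1X/\Br k$ is trivial, and is zero otherwise. Comparing with \eqref{tam} proves the lemma.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{main}]
For $v\in S$ and $x\in k_v$ with $P(x)\ne0$, take the disc around $x$ whose radius is $\varepsilon$ times the distance from $x$ to the roots of $P$ in $\bar k_v$. For a small fixed $\varepsilon>0$, these discs partition the set $P(x)\ne0$, and their products are boxes. They are small in absolute size on bounded sets, and small relative to $|x|$ when $x$ is large. Hence, for large $j$, the set $\cU_j$ is a disjoint union of cells, apart from the locus where some $P(x_v)$ with $v\in S$ vanishes. This locus has measure zero. It has no rational points, since $P(x_w)\ne0$.

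For such a cell, put $\kappa=\sum_{v\in S\setminus\{w\}}\big|\log_q|P(x)|_v\big|$. Since $P$ is separable,
$$n=\log_qB-\kappa+O(1),\qquad b=O(1+\kappa),\qquad N_i\log q_i=d_i\log B+O(1+\kappa).$$
The number of cells with a given $\kappa$ is $\ll(1+\kappa)^{O(1)}$, and each has measure $\asymp Bq^{-\kappa}$.

Lemma \ref{cell} applies to the cells with $\kappa\le\varepsilon'\log B$, for a small fixed $\varepsilon'>0$. The other cells have total measure $O(B^{1-\delta})$, after decreasing $\delta$. They also contain $O(B^{1-\delta})$ rational points. Indeed, by the product formula only cells with $\kappa\ll\log B$ contain rational points. Each of them allows $O(1+Bq^{-\kappa})$ values of $x$, and each $x$ allows $B^{o(1)}$ values of $y$ by the divisor bound. Summing Lemma \ref{cell} gives the asymptotic formula, with both error terms.

The same decomposition gives $\tau(\cU_j)\ll B$. The set $\cU$ is a finite union of products of a set at $w$ and a set away from $w$, and the pairing takes finitely many values. So a nonempty $\cU_j^{\Br}$ contains a point whose component away from $w$ belongs to a fixed finite set, with $P(x_v)\ne0$ for $v\in S$. It then contains a cell with bounded $\kappa$, and $\tau(\cU_j^{\Br})\gg B$.
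\end{proof}

\begin{proof}[Proof of Theorem \ref{sa}]
(1) The condition is necessary because $k$ is discrete in $\bA$ and $X(k)\subset X(\bA)^{\Br}$. For the converse, fix representatives $(\chi,\eta)$ of the Brauer classes, and a compact open group $H_w\subset K_w^\times$ on which all the $\chi_w$ are trivial. Take a point of $(\mathcal V\times X(k_w))\cap X(\bA)^{\Br}$ with $|x_w|_w$ large. Then $(\varpi^{mj}x_w-a)/(\varpi^{mj}(x_w-a))$ is close to $1$, uniformly in $j\ge0$. Since the norm is an open map, there is $u_j\in H_w$ with
$$(\varpi^{mj}x_w,\ \varpi^{dj}u_jy_w)\in X(k_w).$$
If $j$ is a multiple of the orders of all the representatives, this point has the same local invariants as $(x_w,y_w)$. Choose $\cU$ so that it cuts out $\mathcal V$ away from $w$ and contains $\{x_w\}\times y_wH_w$ at $w$. Then $\cU_j^{\Br}$ is nonempty for these $j$. By Theorem \ref{main}, $\mathcal V$ contains rational points with $|x|_w$ arbitrarily large.

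(2) Let $w_1$ be a place of $K$ with $K_{w_1}=k_w$. For $(\chi,\eta)\in\cP$ we have $\eta_w=\chi_{w_1}\circ N_{E/k}$. Take a point of $X(\bA)^{\Br}$. After a small change at $w$, we have $P(x_w)\ne0$. Replace $x_w$ by any large element of $k_w$, keep the components of $y_w$ other than $y_{w_1}$, and solve the equation for $y_{w_1}$. The quotient $y_{w_1}/N_{E/k}(x_w-a)$ does not change, so neither do the local invariants. Now apply (1) to an arbitrary compact open neighbourhood of the component away from $w$.
\end{proof}

\end{document}
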